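\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}[remark]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Smooth convergence of the inverse Monge--Amp\`ere flow\\ on Fano manifolds}
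\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long time behavior of the inverse Monge--Amp\`ere flow, the gradient flow of the Ding functional. On a K\"ahler--Einstein Fano manifold we prove that every solution converges to a K\"ahler--Einstein metric, smoothly and exponentially fast. Collins, Hisamoto and Takahashi had obtained convergence in a weak topology. More generally, if the manifold carries a Mabuchi soliton, then every solution converges to one modulo a fixed one-parameter group, with no symmetry assumption on the initial metric. In the same setting, a weak solution of finite energy becomes smooth in finite time exactly when its initial potential is bounded. The proof rests on a pointwise bound for the speed in terms of a supporting potential, modeled on the supporting cone estimate of Choi and Daskalopoulos for inverse mean curvature flow.
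\end{abstract}

\section{Introduction}

Let $X$ be a Fano manifold of complex dimension $n\ge1$. By a \emph{potential} $\phi$ we mean a smooth Hermitian metric $e^{-\phi}$ on $-K_X$ whose curvature $\om_\phi=\ddb\phi$ is a K\"ahler form. We write $\HH$ for the set of potentials. A metric on $-K_X$ is a volume form, so each $\phi\in\HH$ determines two probability measures and their ratio,
\[
m_\phi=\frac{\om_\phi^n}{\int_X\om_\phi^n},\qquad \mu_\phi=\frac{e^{-\phi}}{\int_Xe^{-\phi}},\qquad \psi_\phi=\frac{\mu_\phi}{m_\phi}.
\]
The function $\rho=\log\psi_\phi$ is the Ricci potential, that is, $\Ric(\om_\phi)-\om_\phi=\ddb\rho$. A smooth family $\phi(t)$ in $\HH$ solves the \emph{inverse Monge--Amp\`ere flow} (IMAF) if
\begin{equation}\label{eq-flow}
\frac{\p}{\p t}\phi=1-\psi_\phi=1-e^{\rho}.
\end{equation}
The stationary solutions are the potentials of K\"ahler--Einstein metrics.

\medskip
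Collins, Hisamoto and Takahashi \cite{CHT} introduced \eqref{eq-flow} as the gradient flow of the Ding functional for the Mabuchi metric. They proved that a solution exists for all $t\ge0$ from every $\phi_0\in\HH$. They showed that the corresponding flow on a canonically polarized manifold converges smoothly. On a Fano manifold with a K\"ahler--Einstein metric they obtained \emph{weak} convergence. Hisamoto \cite{Hi} and Xia \cite{Xia} used the flow to study optimal destabilization, and \cite{Xia} places it in the theory of gradient flows on the metric completion of $\HH$. Klemyatin \cite{Kl} gave convergence criteria, constructed multiplier ideal sheaves from the flow, and proved a lower bound for the potential which is linear in $t$. To our knowledge, it has remained open whether the convergence in the Fano case is smooth.

For the K\"ahler--Ricci flow the corresponding problem is solved. If $X$ has a K\"ahler--Einstein metric or a K\"ahler--Ricci soliton, that flow converges smoothly modulo automorphisms, by work of Perelman, Tian and Zhu \cite{TZ}, and Dervan and Sz\'ekelyhidi \cite{DS}. The starting point there is Perelman's uniform bound on the Ricci potential \cite{ST}, which uses his entropy. We know of no substitute for that entropy along \eqref{eq-flow}.

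\smallskip
Our approach comes from a different flow. Along \eqref{eq-flow} the function $\psi=\psi_\phi$ satisfies
\begin{equation}\label{eq-psi}
\p_t\psi=\psi\,(\Delta\psi+\psi-a(t)),\qquad a(t)=\int_X\psi\,d\mu_\phi .
\end{equation}
The diffusion is fastest where the volume form $\om_\phi^n$ is smallest. The speed $H^{-1}$ of a hypersurface moving by inverse mean curvature obeys an equation of the same \emph{ultra-fast} type. Huisken and Ilmanen \cite{HI} bounded $H^{-1}$ for star-shaped solutions independently of its initial values; see \cite{GWZ} for an anisotropic version. Choi and Daskalopoulos \cite{CD} found a maximum principle argument for bounds of this kind. They observed that a \emph{cone supporting the solution} provides a strictly superharmonic weight. Dividing the speed by this weight produces a damping term of higher order than the reaction term. We carry this mechanism over to \eqref{eq-flow}, with a K\"ahler potential in place of the cone.

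\medskip
The limits in our theorem are the following self-similar solutions. Our normalization of the gradient $\nabla$ is fixed in Section \ref{sec-prelim}.

\begin{example}[Mabuchi solitons]\label{ex-soliton}
A potential $\phi_*$ is a \emph{Mabuchi soliton} \cite{Ma} if the real vector field $\xi=\nabla(1-\psi_{\phi_*})$ is holomorphic. Let $\sigma_t$ be the flow of $\xi$. Since $\mathcal L_\xi\om_{\phi_*}=-\ddb\psi_{\phi_*}$, there is a constant $c$ with $\frac{d}{dt}\big|_{t=0}\sigma_t^*\phi_*=1-\psi_{\phi_*}-c$. Integration against $\mu_{\phi_*}$ gives $c=1-\int\psi_{\phi_*}d\mu_{\phi_*}$. We call
\[
\Sigma_t\phi:=\sigma_t^*\phi+ct\qquad(\phi\in\HH,\ t\in\R)
\]
the \emph{group of the soliton}. Each $\Sigma_s$ maps solutions of the IMAF to solutions, and $t\mapsto\Sigma_t\phi_*$ is a solution for all $t\in\R$. The K\"ahler--Einstein case is $\xi=0$, and then $\Sigma_t$ is the identity. We refer to \cite{Ma,Yao,HL} for examples with $\xi\neq0$ and for existence criteria.
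\end{example}

\begin{theorem}\label{thm-main}
Let $X$ be a Fano manifold which admits a Mabuchi soliton, with group $\Sigma_t$. Let $\phi(t)$ be the solution to the IMAF from an arbitrary $\phi_0\in\HH$. Then there are a Mabuchi soliton $\phi_\infty$ with the same group and constants $\e>0$, $C_k<\infty$ such that
\[
\|\Sigma_{-t}\phi(t)-\phi_\infty\|_{C^k(X)}\le C_k\,e^{-\e t}\qquad\text{for all }t\ge0,\ k\ge0.
\]
In particular, if $X$ admits a K\"ahler--Einstein metric, then $\om_{\phi(t)}$ converges exponentially fast in $C^\infty$ to a K\"ahler--Einstein metric.
\end{theorem}

\begin{remark}\quad
\begin{enumerate}[(i)]
\item No assumption is made on the automorphism group of $X$. The initial metric need not be invariant under the flow of $J\xi$.
\item The hypothesis is necessary. If $f_t^*\om_{\phi(t)}$ converges smoothly to a K\"ahler form for some automorphisms $f_t$, then the limit is a Mabuchi soliton, by Lemma \ref{lem-evol}(3) and Lemma \ref{lem-futaki}. We do not treat the asymptotics of the flow on manifolds without a soliton.
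\end{enumerate}
\end{remark}

Our estimates do not involve derivatives of $\phi_0$, so they also apply to singular initial data. Let $d$ be the distance of the Mabuchi metric $\|v\|_\phi^2=\int v^2dm_\phi$ on $\HH$. By Darvas \cite{Da17}, the completion of $(\HH,d)$ is the finite energy class $\EE^2$. It consists of singular metrics of semipositive curvature and contains all the bounded ones. The IMAF does not increase $d$ (Proposition \ref{prop-contr}), which justifies the next definition.

\begin{definition}[Weak solutions]\label{def-weak}
Let $P_t:\HH\to\HH$ be the solution operator of \eqref{eq-flow}, extended to $\EE^2$ by continuity. The \emph{weak solution} from $\phi_0\in\EE^2$ is $t\mapsto P_t\phi_0$.
\end{definition}

\begin{theorem}\label{thm-weak}
Let $X$ admit a Mabuchi soliton $\phi_*$, and let $\phi_0\in\EE^2$.
\begin{enumerate}[\em (i)]
\item Suppose $\sup|\phi_0-\phi_*|\le N$. There are $t_0$ and $C$, depending only on $X$, $\phi_*$ and $N$, such that $P_t\phi_0$ is a smooth solution for $t\ge t_0$ and
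\begin{equation}\label{eq-attain}
\sup|P_t\phi_0-\phi_0|\le C\,t^{\frac1{n+1}}\qquad\text{for }0\le t\le1 .
\end{equation}
Consequently $P_t\phi_0$ converges as in Theorem \ref{thm-main}.
\item If $\phi_0-\phi_*$ is unbounded, then $P_t\phi_0-\phi_*$ is unbounded for every $t$.
\end{enumerate}
\end{theorem}

\begin{remark}
The waiting time in (i) cannot be removed. If $\phi_0$ is bounded and discontinuous, then \eqref{eq-attain} shows that $P_t\phi_0$ is discontinuous for all small $t$. Singularities also persist for a positive time under inverse mean curvature flow \cite{CH}.
\end{remark}

Both theorems rely on the following counterpart of the estimate in \cite{CD}. It holds on every Fano manifold, and no curvature bound enters the constant.

\begin{theorem}\label{thm-speed}
Let $\phi(t)$, $t\in[0,T]$, be a solution to the IMAF. Suppose that there are a smooth family $\chi(t)\in\HH$ and a constant $K$ with
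\begin{equation}\label{eq-support}
\chi\le\phi\le\chi+K,\qquad \psi_\chi\le K,\qquad \p_t\chi\le1\qquad\text{on }X\times[0,T].
\end{equation}
Then
\[
e^{\rho}\le C\left(1+t^{-\frac n{n+1}}\right)\qquad\text{on }X\times(0,T]
\]
for a constant $C=C(n,K)$.
\end{theorem}

Quotients of the speed by a height function go back to Tso \cite{Tso}, and bounds for $\rho$ on finite time intervals are part of the existence proof in \cite{CHT}. From \cite{CD} we take the form of Theorem \ref{thm-speed} and the way it is used. One first finds a barrier that supports the solution, then converts it into a speed bound which ignores the initial data, and then obtains uniform parabolicity.

The main new point is that \emph{a translate of the soliton supports the solution for all time} (Proposition \ref{prop-support}). We prove this by comparison with an auxiliary Monge--Amp\`ere equation, a method used for $L^\infty$ estimates in \cite{GPT} and, for parabolic equations, in \cite{CCh}. Our auxiliary equation is built from a \emph{later} time slice of the flow. This yields a definite gain on each unit time interval, so errors do not accumulate.

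\medskip
\emph{The paper is organized as follows.} Section \ref{sec-prelim} contains the evolution equations and the results we quote from pluripotential theory. In Section \ref{sec-speed} we prove Theorem \ref{thm-speed} and a matching lower bound. In Section \ref{sec-conv} we construct the supporting potential and prove Theorems \ref{thm-main} and \ref{thm-weak}. Appendix \ref{app-dist} shows that the flow does not increase distances, Appendix \ref{app-higher} gives the higher order estimates, and Appendix \ref{app-soliton} compares the groups of two solitons.

\section{Preliminaries}\label{sec-prelim}

Write $\om_\phi=ig_{j\bar k}dz^j\wedge d\bar z^k$. For real functions $f$ and $h$ we set
\[
\Delta f=g^{j\bar k}f_{j\bar k},\qquad \nabla f=\mathrm{Re}\,(g^{j\bar k}f_{\bar k}\p_j),\qquad \la\nabla f,\nabla h\ra=\mathrm{Re}\,(g^{j\bar k}f_jh_{\bar k}).
\]
Then $\mathcal L_{\nabla f}\om_\phi=\ddb f$ and $\mathcal L_{J\nabla f}\om_\phi=0$. If $\phi,\chi\in\HH$, then $v=\phi-\chi$ is a function on $X$, and
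\begin{equation}\label{eq-vol}
\psi_\phi=\psi_\chi\,\frac{e^{-v}}{\int e^{-v}d\mu_\chi}\,\frac{\om_\chi^n}{\om_\phi^n}.
\end{equation}
Differentiating, we obtain for any smooth function $v$
\begin{equation}\label{eq-lin}
\frac{d}{ds}\Big|_{s=0}\psi_{\phi+sv}=-\psi_\phi\Big(\Delta v+v-\int v\,d\mu_\phi\Big).
\end{equation}
Along a solution we omit the subscript $\phi$ from $\psi$, $m$ and $\mu$, and we put
\[
\square:=\p_t-\psi\Delta,\qquad a=\int\psi\,d\mu=\int\psi^2\,dm .
\]

\begin{lemma}\label{lem-evol}
Let $\phi(t)$ be a solution to the IMAF.
\begin{enumerate}[\em (1)]
\item $\square\psi=\psi(\psi-a)$.
\item If $\chi(t)$ is a smooth family in $\HH$, then
\[
\square(\phi-\chi)=1-\p_t\chi-(n+1)\psi+\psi\tr_{\om_\phi}\om_\chi.
\]
\item $\frac{d}{dt}a=-2\left(\int|\nabla\psi|^2d\mu-\Var_\mu\psi\right)$.
\item If $\om$ is a fixed K\"ahler form with bisectional curvature at least $-B$, where $B\ge0$, then
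\[
\square\log\tr_\om\om_\phi\le\psi+B\,\psi\tr_{\om_\phi}\om .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Formula (1) is \eqref{eq-lin} with $v=1-\psi$. Formula (2) follows from $\Delta(\phi-\chi)=n-\tr_{\om_\phi}\om_\chi$. Since $\p_tm=-(\Delta\psi)\,m$, (1) gives
\[
\frac{da}{dt}=\int\psi^2\Delta\psi\,dm+2\int\psi^2(\psi-a)\,dm ,
\]
and (3) follows by integration by parts. For (4), let $S=\tr_\om\om_\phi$. Then
\[
\p_tS=-\tr_\om\ddb e^\rho\le-\psi\tr_\om\ddb\rho=-\psi\big(\tr_\om\Ric(\om_\phi)-S\big).
\]
We combine this with the Aubin--Yau inequality (see \cite{Yau,Siu})
\[
\Delta\log S\ge-S^{-1}\tr_\om\Ric(\om_\phi)-B\tr_{\om_\phi}\om .
\]
The Ricci terms cancel, and (4) follows.
\end{proof}

\begin{lemma}[Futaki \cite{Fu}]\label{lem-futaki}
For every $\phi\in\HH$ and every smooth real function $f$,
\[
\Var_{\mu_\phi}f\le\int|\nabla f|^2d\mu_\phi ,
\]
with equality if and only if $\nabla f$ is holomorphic.
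\end{lemma}

Thus $a\ge1$ is non-increasing, and its derivative vanishes exactly at Mabuchi solitons. Next we collect what we need from pluripotential theory.

\begin{lemma}\label{lem-pluri}
Fix $\phi_*\in\HH$ and $N>0$.
\begin{enumerate}[\em (1)]
\item There is a constant $C_0$ such that every $\phi=\phi_*+v\in\HH$ satisfies
\[
\|v\|_{L^2(m_{\phi_*})}+\|v\|_{L^2(m_\phi)}\le C_0\,d(\phi,\phi_*).
\]
\item If $d(\phi,\phi_*)\le N$, then $|\sup v|\le C$ and $\int e^{-4v}dm_{\phi_*}\le C$, where $C=C(X,\phi_*,N)$.
\item Let $f>0$ be smooth, with $\int f\,dm_{\phi_*}=1$ and $\|f\|_{L^2(m_{\phi_*})}\le N$. Then there is $\phi_*+w\in\HH$ with $m_{\phi_*+w}=f\,m_{\phi_*}$ and $-C(X,\phi_*,N)\le w\le0$.
\end{enumerate}
\end{lemma}

Part (1) is due to Darvas \cite{Da15}. It bounds $\int|v|\,dm_{\phi_*}$, hence $\sup v$, and it bounds the energy $\int|v|\,dm_\phi$. Part (2) is then the uniform Skoda theorem on sets of bounded energy \cite{Ze,BBEGZ}. Part (3) combines the theorems of Yau \cite{Yau} and Ko\l odziej \cite{Ko}.

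We also use that each $\Sigma_t$ is an isometry of $(\HH,d)$, and that $d(\phi,\chi)$ is at most the length of the affine segment from $\phi$ to $\chi$. In particular $d(\phi,\chi)\le\sup|\phi-\chi|$.

The last preliminary is an analogue of the theorem of Calabi and Chen \cite{CC} for the Calabi flow; compare \cite{CHT,Xia}. For completeness it is proved in Appendix \ref{app-dist}.

\begin{prop}\label{prop-contr}
If $\phi(t)$ and $\phi'(t)$ are solutions to the IMAF, then $d(\phi(t),\phi'(t))$ is non-increasing. In particular, a solution is determined by its initial value.
\end{prop}

\section{$L^\infty$ bound of $e^{\rho}$}\label{sec-speed}

\begin{proof}[Proof of Theorem \ref{thm-speed}]
Let $v=\phi-\chi$, so that $0\le v\le K$. By \eqref{eq-vol} and \eqref{eq-support},
\[
\psi\le Ke^K\,\frac{\om_\chi^n}{\om_\phi^n}.
\]
The inequality between arithmetic and geometric means gives $\tr_{\om_\phi}\om_\chi\ge c_1\psi^{1/n}$ with $c_1=n(Ke^K)^{-1/n}$. Since $\p_t\chi\le1$, Lemma \ref{lem-evol}(2) implies
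\begin{equation}\label{eq-weight}
\square v\ge c_1\psi^{1+\frac1n}-(n+1)\psi .
\end{equation}
So the weight $1+v$ is a strict supersolution wherever $\psi$ is large, by a margin of order higher than $\psi$.

Fix $t_1\in(0,T]$ and consider
\[
w:=t^{\frac n{n+1}}\,\frac{\psi}{1+v}\qquad\text{on }X\times[0,t_1].
\]
Its maximum is attained at a point $(x_0,t_0)$ with $t_0>0$. For a positive function $f$ we have $\square\log f=\square f/f+\psi|\nabla\log f|^2$. At $(x_0,t_0)$ we have $\nabla\log\psi=\nabla\log(1+v)$, so the two gradient terms in $\square\log w$ cancel. By Lemma \ref{lem-evol}(1) and \eqref{eq-weight},
\[
0\le\square\log w=\frac{n}{(n+1)t_0}+\psi-a-\frac{\square v}{1+v}
\le\frac1{t_0}+(n+2)\psi-\frac{c_1}{1+K}\,\psi^{1+\frac1n}.
\]
Young's inequality gives $\psi^{1+1/n}\le C(1+t_0^{-1})$ at this point. Hence
\[
w\le C\big(1+t_0^{\frac n{n+1}}\big)\le C\big(1+t_1^{\frac n{n+1}}\big)\qquad\text{on }X\times[0,t_1].
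\]
Evaluating at $t=t_1$ and using $1+v\le1+K$, we obtain the theorem.
\end{proof}

The upper bound controls the non-local term $a$ in \eqref{eq-psi}. This leads to a lower bound for $\psi$, valid after a waiting time and again independent of the initial data.

\begin{prop}\label{prop-lower}
In addition to \eqref{eq-support}, assume that $\p_t\chi\le1-\beta$ for some $\beta\in(0,1]$. Then
\[
\psi\ge c(n,K,\beta)>0\qquad\text{for }1+8K/\beta\le t\le T .
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm-speed}, $a\le\max\psi\le C_1(n,K)$ for $t\ge1$. Set
\[
\delta=\frac{\beta}{2(n+1)},\qquad A=\frac{\delta}{2K},\qquad \gamma=\min\Big(1,\frac{A\beta}{4C_1}\Big),\qquad W=\psi^\gamma+Av\ge0,
\]
where $v=\phi-\chi$. Consider a point with $t\ge1$ and $W<\delta$. There $\psi^\gamma<\delta<1$, and so $\psi<\delta$. Lemma \ref{lem-evol}(2) gives $\square v\ge\beta-(n+1)\delta=\beta/2$. Since $s\mapsto s^\gamma$ is concave, Lemma \ref{lem-evol}(1) gives $\square\psi^\gamma\ge-\gamma a\psi^\gamma\ge-\gamma C_1$. Therefore $\square W\ge A\beta/4$ at such a point.

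It follows that the Lipschitz function $\min_XW$ has derivative at least $A\beta/4$ at almost every $t\ge1$ where it is less than $\delta$. Hence $W\ge\delta$ for $t\ge1+4\delta/(A\beta)=1+8K/\beta$. For these times $\psi^\gamma\ge\delta-AK=\delta/2$.
\end{proof}

\section{Smooth convergence of solutions}\label{sec-conv}

Throughout this section $\phi_*$ is a Mabuchi soliton with group $\Sigma_t$, and
\[
\chi(t)=\Sigma_t\phi_*,\qquad \beta=\min\psi_{\phi_*}\in(0,1],\qquad \Lambda=\max\psi_{\phi_*}.
\]
Note that $\beta\le\psi_{\chi(t)}\le\Lambda$ for all $t$.

The plan is as follows. Proposition \ref{prop-contr} keeps $\phi(t)$ at bounded Mabuchi distance from $\chi(t)$. We first turn this into a pointwise bound, so that a translate of $\chi(t)$ supports the solution. Section \ref{sec-speed} then makes the flow uniformly parabolic. It remains to identify the limit and to find the rate of convergence.

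\begin{prop}\label{prop-support}
Let $\phi(t)$ be a solution to the IMAF with $\sup|\phi(0)-\phi_*|\le N$. Then
\[
|\phi(t)-\chi(t)|\le K_1(X,\phi_*,N)\qquad\text{on }X\times[0,\infty).
\]
\end{prop}

\begin{proof}
All constants depend only on $X$, $\phi_*$ and $N$. Let $v=\phi-\chi$. By Proposition \ref{prop-contr},
\[
d(\Sigma_{-t}\phi(t),\phi_*)=d(\phi(t),\chi(t))\le N.
\]
Lemma \ref{lem-pluri}(2) therefore gives, for all $t\ge0$,
\begin{equation}\label{eq-int}
|\sup_Xv(t)|\le C,\qquad \int e^{-4v(t)}dm_{\chi(t)}\le C .
\end{equation}
It remains to bound $v$ from below. Both $\phi$ and $\chi$ solve \eqref{eq-flow}, so
\begin{equation}\label{eq-vt}
\p_tv=\psi_\chi-\psi\le\Lambda .
\end{equation}

Fix $t_0\ge0$, and put $t_1=t_0+1$ and $\om_1=\om_{\chi(t_1)}$. Since $\om_{\chi(t)}=\sigma_t^*\om_{\phi_*}$, there is $\theta\in(0,1)$, independent of $t_0$, such that
\begin{equation}\label{eq-theta}
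\theta\,\om_1\le\om_{\chi(t)}\le\theta^{-1}\om_1\qquad\text{for }t\in[t_0,t_1].
\end{equation}
We build a barrier from the \emph{final} slice of this interval. Let
\[
b=\Big(\int e^{-2v(t_1)}dm_{\chi(t_1)}\Big)^{-1}.
\]
By \eqref{eq-int}, $C^{-1}\le b\le C$, and $be^{-2v(t_1)}$ is bounded in $L^2(m_{\chi(t_1)})$. The map $\sigma_{t_1}$ is a holomorphic isometry from $(X,\om_1)$ to $(X,\om_{\phi_*})$. So Lemma \ref{lem-pluri}(3) provides a smooth function $w$ with $\om_1+\ddb w>0$ and
\begin{equation}\label{eq-aux}
(\om_1+\ddb w)^n=b\,e^{-2v(t_1)}\om_1^n,\qquad -C_2\le w\le0,
\end{equation}
where $C_2>0$ does not depend on $t_0$. Set
\[
\e=\min\Big(\theta,\frac{\beta}{4C_2}\Big),\qquad \zeta(t)=\min_X\big(v(t)-\e w\big).
\]
Then
\begin{equation}\label{eq-zeta}
\min_Xv(t)\le\zeta(t)\le\min_Xv(t)+\beta/4 .
\end{equation}

\begin{claim}\label{claim-gain}
There is $K_0$, independent of $t_0$, such that $\zeta'(t)\ge\beta/2$ for almost every $t\in[t_0,t_1]$ with $\zeta(t)\le-K_0$.
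\end{claim}

\begin{proof}[Proof of Claim \ref{claim-gain}]
Let $x$ be a minimum point of $v(t)-\e w$. At $x$ we have $\ddb v\ge\e\,\ddb w$. By \eqref{eq-theta} and the choice of $\e$,
\[
\om_{\phi(t)}\ge\om_{\chi(t)}+\e\,\ddb w\ge\e\,(\om_1+\ddb w).
\]
By \eqref{eq-vt}, $v(x,t_1)\le v(x,t)+\Lambda$. Hence \eqref{eq-aux} and \eqref{eq-theta} give
\[
\om_{\phi(t)}^n\ge\e^nb\,e^{-2v(x,t_1)}\om_1^n\ge C^{-1}e^{-2v(x,t)}\om_{\chi(t)}^n\qquad\text{at }x.
\]
We insert this into \eqref{eq-vol} and use $\int e^{-v}d\mu_\chi\ge e^{-\sup v}\ge C^{-1}$. The result is
\[
\psi(x,t)\le C_3\,e^{v(x,t)}\le C_3\,e^{\zeta(t)},
\]
where the last step uses $w\le0$. Choose $K_0$ with $C_3e^{-K_0}\le\beta/2$. If $\zeta(t)\le-K_0$, then $\p_tv(x,t)=\psi_\chi-\psi\ge\beta/2$. The function $\zeta$ is Lipschitz, and $\zeta'(t)=\p_tv(x,t)$ wherever it is differentiable. This proves the claim.
\end{proof}

By the claim, $\zeta(t)\ge\min\big(\zeta(t_0)+\frac\beta2(t-t_0),\,-K_0\big)$ on $[t_0,t_1]$. Together with \eqref{eq-zeta} this gives
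\begin{equation}\label{eq-step}
\min_Xv(t)\ge\min\Big(\min_Xv(t_0)+\frac\beta2(t-t_0),\,-K_0\Big)-\frac\beta4,\qquad t\in[t_0,t_0+1].
\end{equation}
At $t=t_0+1$ the gain $\beta/2$ exceeds the loss $\beta/4$. By induction, $\min_Xv(j)\ge-\max(N,K_0+1)$ for all integers $j\ge0$. One more application of \eqref{eq-step} covers the intermediate times.
\end{proof}

\begin{cor}\label{cor-est}
Under the assumptions of Proposition \ref{prop-support}, there are $t_0$, $C$ and $C_k$, depending only on $X$, $\phi_*$, $N$ and $k$, such that
\begin{equation}\label{eq-speedall}
\psi\le C\big(1+t^{-\frac n{n+1}}\big)\qquad\text{for all }t>0,
\end{equation}
and such that $\tilde\phi(t):=\Sigma_{-t}\phi(t)$ satisfies
\begin{equation}\label{eq-ck}
\om_{\tilde\phi(t)}\ge C^{-1}\om_{\phi_*},\qquad\|\tilde\phi(t)-\phi_*\|_{C^k(X)}\le C_k\qquad\text{for }t\ge t_0 .
\end{equation}
The time $t_0$ and the constant $C$ do not depend on $k$.
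\end{cor}

\begin{proof}
The family $\chi(t)-K_1$ satisfies \eqref{eq-support} with $K=\max(2K_1,\Lambda)$, and its time derivative is $1-\psi_\chi\le1-\beta$. Theorem \ref{thm-speed} gives \eqref{eq-speedall}. Proposition \ref{prop-lower} gives $\psi\ge c>0$ for $t\ge1+8K/\beta$.

For $s\ge1+8K/\beta$, consider the solution $t\mapsto\Sigma_{-s}\phi(s+t)$ on $[0,2]$. It differs from $\phi_*$ by at most $K_1+\sup_{0\le t\le2}\sup_X|\Sigma_t\phi_*-\phi_*|$, and its function $\psi$ is bounded above and below by positive constants. Lemma \ref{lem-higher} applies to it. Its value at $t=2$ is $\Sigma_2\tilde\phi(s+2)$, so \eqref{eq-ck} holds with $t_0=3+8K/\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\emph{Step 1: a subsequence converges to a soliton.} Let $t_j\to\infty$. By \eqref{eq-ck} and the equation, a subsequence of the solutions
\[
t\mapsto\Sigma_{-t_j}\phi(t_j+t)=\Sigma_t\tilde\phi(t_j+t)
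\]
converges smoothly on compact time intervals. The limit is a solution $\phi'(t)$ defined for all $t\in\R$, and
\begin{equation}\label{eq-parallel}
|\phi'(t)-\Sigma_t\phi_*|\le K_1\qquad\text{for all }t\in\R .
\end{equation}
The quantity $a$ is invariant under $\Sigma_s$, and along $\phi(t)$ it is non-increasing and bounded below. So it is constant along $\phi'(t)$. By Lemma \ref{lem-evol}(3) and Lemma \ref{lem-futaki}, every $\phi'(s)$ is a Mabuchi soliton.

Let $\Sigma^{(s)}$ be the group of $\phi'(s)$. By uniqueness, $\phi'(t)=\Sigma^{(s)}_{t-s}\phi'(s)$ for $t\ge s$. A vector field is invariant under its own flow, and $a$ is constant, so $\Sigma^{(t)}=\Sigma^{(s)}$. Call this common group $\Sigma'$, and put $\phi_\infty=\phi'(0)$. Then $\phi'(t)=\Sigma'_t\phi_\infty$ for all $t\in\R$. By \eqref{eq-parallel} and Lemma \ref{lem-group}, $\Sigma'=\Sigma$.

\smallskip
\emph{Step 2: the whole flow converges.} Let $\mathcal S$ be the set of $\eta\in\HH$ for which $t\mapsto\Sigma_t\eta$ is a solution. By Step 1, $\phi_\infty\in\mathcal S$. For $\eta\in\mathcal S$, Proposition \ref{prop-contr} shows that
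\[
d(\tilde\phi(t),\eta)=d(\phi(t),\Sigma_t\eta)
\]
is non-increasing. In particular $\ell(t):=d(\tilde\phi(t),\phi_\infty)$ is non-increasing. It tends to zero along the subsequence of Step 1, so $\ell(t)\to0$. By Lemma \ref{lem-pluri}(1) and \eqref{eq-ck}, the function $u(t):=\tilde\phi(t)-\phi_\infty$ tends to zero in $C^\infty$.

The same monotonicity gives $d(\phi_\infty,\eta)\le d(\tilde\phi(t),\eta)$. Hence
\begin{equation}\label{eq-near}
\ell(t)\le2\,d(\tilde\phi(t),\eta)\qquad\text{for all }\eta\in\mathcal S,\ t\ge0 .
\end{equation}

\smallskip
\emph{Step 3: the rate.} In this step $\Delta$, $\nabla$, $m$, $\mu$ and $\psi_\infty$ refer to $\phi_\infty$. Thus $\xi=-\nabla\psi_\infty$. Differentiating $\phi(t)=\Sigma_t\phi_\infty+u(t)\circ\sigma_t$, we find
\begin{equation}\label{eq-u}
\p_tu=\psi_\infty-\psi_{\phi_\infty+u}-\xi u .
\end{equation}
By \eqref{eq-lin}, the linearization of the right hand side at $u=0$ is
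\[
Lv=\psi_\infty\Delta v+\la\nabla\psi_\infty,\nabla v\ra+\psi_\infty\Big(v-\int v\,d\mu\Big).
\]
This operator is self-adjoint on $L^2(m)$ and has discrete spectrum. Moreover
\[
\int v\,Lv\,dm=-\int|\nabla v|^2d\mu+\Var_\mu v .
\]
By Lemma \ref{lem-futaki}, $L\le0$, and $\nabla h$ is holomorphic for every $h\in\ker L$. Let $-\lambda<0$ be the largest non-zero eigenvalue of $L$.

Each $h\in\ker L$ is tangent to a curve in $\mathcal S$. Indeed, the holomorphic field $J\nabla h$ preserves $\om_{\phi_\infty}$, hence $\psi_\infty$, hence $\xi$. As both fields are holomorphic, $[\nabla h,\xi]=-J[J\nabla h,\xi]=0$. So the flow $f_s$ of $\nabla h$ commutes with $\sigma_t$. For a suitable constant $c_h$ we conclude that
\begin{equation}\label{eq-curve}
\eta_s:=f_s^*\phi_\infty+c_hs\in\mathcal S,\qquad\eta_s=\phi_\infty+sh+O(s^2)\quad\text{in }C^\infty .
\end{equation}

Let $C_0$ be the constant of Lemma \ref{lem-pluri}(1) for $\phi_\infty$, and choose $\tau>0$ with $2C_0e^{-\lambda\tau}<1/2$.

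\begin{claim}\label{claim-rate}
For all large $t$ we have $\ell(t+\tau)\le\ell(t)/2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-rate}]
Suppose the inequality fails along a sequence $t_j\to\infty$. Then $\ell_j:=\ell(t_j)>0$. The functions $v_j(t)=u(t_j+t)/\ell_j$ satisfy $\|v_j(t)\|_{L^2(m)}\le C_0$ for all $t\ge0$.

Write $\psi_\infty-\psi_{\phi_\infty+u}$ as the integral of \eqref{eq-lin} along the segment from $\phi_\infty$ to $\phi_\infty+u$. Then \eqref{eq-u} becomes a linear parabolic equation for $v_j$, whose coefficients converge smoothly to those of $\p_tv=Lv$. Its non-local term is bounded in every $C^k(X)$ by a multiple of $\|v_j(t)\|_{L^2(m)}$. By interior estimates, a subsequence of $v_j$ converges in $C^\infty(X)$, locally uniformly in $t>0$, to a solution $v$ of $\p_tv=Lv$ with $\|v(t)\|_{L^2(m)}\le C_0$.

The projection $h$ of $v(t)$ to $\ker L$ does not depend on $t$, and
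\[
\|v(\tau)-h\|_{L^2(m)}\le C_0e^{-\lambda\tau}.
\]
We apply \eqref{eq-near} with $\eta=\eta_{\ell_j}$ from \eqref{eq-curve}, and bound the distance by the length of the affine segment. Both endpoints converge smoothly to $\phi_\infty$, so
\[
\ell(t_j+\tau)\le2\,d\big(\tilde\phi(t_j+\tau),\eta_{\ell_j}\big)\le\big(2C_0e^{-\lambda\tau}+o(1)\big)\,\ell_j .
\]
This contradicts the choice of $t_j$.
\end{proof}

By the claim, $\ell(t)$ decays exponentially, and so does $\|u(t)\|_{L^2(m)}$. Interpolation with \eqref{eq-ck} gives decay of every $C^k$ norm at half that rate. Finally, if $\phi_*$ is K\"ahler--Einstein, then $\Sigma_t$ is the identity and $\nabla\psi_\infty=0$. So $\psi_\infty=1$, and $\om_{\phi_\infty}$ is K\"ahler--Einstein.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-weak}]
By \cite{BK} there are $\phi_j\in\HH$ decreasing to $\phi_0$. By \cite{Da17,Da15}, such a sequence converges in $d$, and convergence in $d$ implies convergence in $L^1$. Hence $P_t\phi_j\to P_t\phi_0$ in $L^1$ for each $t$. We also use that an inequality between plurisubharmonic functions holds everywhere once it holds almost everywhere.

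Since $\psi>0$, we have $P_t\phi_j\le\phi_j+t$. Therefore $P_t\phi_0\le\phi_0+t$, which proves (ii).

In case (i), $\sup|\phi_j-\phi_*|\le N+1$ for large $j$, so Corollary \ref{cor-est} holds uniformly in $j$. By \eqref{eq-ck}, the solutions $P_t\phi_j$ converge smoothly for $t\ge t_0$. Thus $P_t\phi_0$ is a smooth solution for these times, and Theorem \ref{thm-main} applies to it. Integrating \eqref{eq-speedall} gives $P_t\phi_j\ge\phi_j-Ct^{1/(n+1)}$ for $t\le1$. Letting $j\to\infty$, and recalling $P_t\phi_0\le\phi_0+t$, we obtain \eqref{eq-attain}.
\end{proof}

\appendix
\section{Appendix}

\subsection{Distance between two solutions}\label{app-dist}

The Ding functional is $D=-E+G$. Here $G(\phi)=-\log\int e^{-\phi}$, and $E$ is the Monge--Amp\`ere energy, whose differential at $\phi$ is $m_\phi$. We use three known facts.

\begin{enumerate}[(a)]
\item (Chen \cite{Ch}.) Any $\chi,\phi\in\HH$ are joined by a weak geodesic $(u_s)_{s\in[0,1]}$ with $u_0=\chi$ and $u_1=\phi$, which is of class $C^1$ on $X\times[0,1]$. If $\phi(t)$ is a smooth curve in $\HH$ through $\phi$, then at that point
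\[
\frac12\frac{d}{dt}\,d(\chi,\phi(t))^2=\int\dot u_1\,\p_t\phi\;dm_\phi ,\qquad\dot u_1=\p_su_s|_{s=1}.
\]
\item The function $s\mapsto E(u_s)$ is affine, and $E(u_s)\le E(\phi)+\int(u_s-\phi)\,dm_\phi$; see \cite{Be,BBEGZ}.
\item (Berndtsson \cite{Be}.) The function $s\mapsto G(u_s)$ is convex.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop-contr}]
Letting $s\to1$ in (b) and (c), we get
\[
\int\dot u_1\,dm_\phi\le E(\phi)-E(\chi),\qquad\int\dot u_1\,d\mu_\phi\ge G(\phi)-G(\chi).
\]
Along a solution, $\p_t\phi\;m_\phi=m_\phi-\mu_\phi$. So (a) gives, for every fixed $\chi\in\HH$,
\begin{equation}\label{eq-evi}
\frac12\frac{d}{dt}\,d(\chi,\phi(t))^2\le D(\chi)-D(\phi(t)).
\end{equation}
Let $q(t)=d(\phi(t),\phi'(t))^2$ and $h>0$. Integrate \eqref{eq-evi} over $[t,t+h]$, once for $\phi$ with $\chi=\phi'(t+h)$, and once for $\phi'$ with $\chi=\phi(t)$. The sum of the two inequalities is
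\[
q(t+h)-q(t)\le2\int_t^{t+h}\big[D(\phi'(t+h))-D(\phi'(s))+D(\phi(t))-D(\phi(s))\big]\,ds .
\]
The right hand side is $O(h^2)$, locally uniformly in $t$. Summing over finer and finer partitions shows that $q$ is non-increasing.
\end{proof}

\subsection{Higher order estimates}\label{app-higher}

Once $\psi$ is bounded on both sides, the remaining estimates follow the usual pattern. The time weight in the Laplacian estimate is the one used for the K\"ahler--Ricci flow in \cite{SoT}.

\begin{lemma}\label{lem-higher}
Fix $\phi_*\in\HH$. Let $\phi(t)$, $t\in[0,2]$, be a solution to the IMAF with
\[
|\phi-\phi_*|\le K,\qquad K^{-1}\le\psi\le K.
\]
Then $\om_{\phi(2)}\ge C^{-1}\om_{\phi_*}$ and $\|\phi(2)-\phi_*\|_{C^k(X)}\le C_k$, where $C=C(X,\phi_*,K)$ and $C_k=C_k(X,\phi_*,K)$.
\end{lemma}

\begin{proof}
Write $\om=\om_{\phi_*}$, $v=\phi-\phi_*$, $S=\tr_\om\om_\phi$ and $R=\tr_{\om_\phi}\om$. By \eqref{eq-vol}, $C^{-1}\le\om_\phi^n/\om^n\le C$, and hence $S\le CR^{n-1}$. Let
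\[
Q=t\log S-(2B+1)v,
\]
with $B$ as in Lemma \ref{lem-evol}(4). Parts (2) and (4) of that lemma give
\[
\square Q\le\log S+C-\psi R\le(n-1)\log R+C-K^{-1}R .
\]
If $Q$ attains its maximum over $X\times[0,2]$ at a positive time, then $R\le C$ there, and so $S\le C$ there. In any case $Q\le C$. Thus $C^{-1}\om\le\om_\phi\le C\om$ for $t\in[1,2]$.

On this interval, Lemma \ref{lem-evol}(1) is a uniformly parabolic equation for $\psi$ with bounded right hand side. By the Krylov--Safonov estimate \cite{Li}, $\psi$ is H\"older continuous in space and time on a smaller interval ending at $t=2$. As $\ddb v$ is bounded, $v(t)$ is bounded in $C^1(X)$. So \eqref{eq-vol} is, on each time slice, a complex Monge--Amp\`ere equation with a positive H\"older continuous right hand side and a solution of bounded Laplacian. For such equations there is an interior $C^{2,\alpha}$ estimate \cite{Wa}. It bounds $v(t)$ in $C^{2,\alpha}(X)$ for some $\alpha>0$.

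Now suppose $v(t)$ is bounded in $C^{k,\alpha}(X)$ for some $k\ge2$. Since $|\p_tv|\le K+1$, interpolation shows that the spatial derivatives of $v$ up to order $k$ are H\"older continuous in space and time. The function $a(t)$ is H\"older continuous too. Parabolic Schauder estimates, applied to \eqref{eq-psi} and its spatial derivatives, bound $\psi(t)$ in $C^{k,\alpha'}(X)$ on a smaller interval, for some $\alpha'>0$. Elliptic Schauder estimates for \eqref{eq-vol} then bound $v(t)$ in $C^{k+2,\alpha'}(X)$. The lemma follows by induction.
\end{proof}

\subsection{Solitons at bounded distance}\label{app-soliton}

\begin{lemma}\label{lem-group}
Let $\phi$ and $\phi'$ be Mabuchi solitons on $X$, with groups $\Sigma$ and $\Sigma'$. If $|\Sigma_t\phi-\Sigma'_t\phi'|$ is bounded on $X\times\R$, then $\Sigma=\Sigma'$.
\end{lemma}

\begin{proof}
Let $(\xi,c)$ and $(\xi',c')$ be the data of Example \ref{ex-soliton}. Choose $k$ such that $-kK_X$ is very ample. Each $\eta\in\HH$ defines a Hermitian norm on $H^0(X,-kK_X)$ by
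\[
\|s\|_\eta^2=\int|s|^2e^{-k\eta}\,d\mu_\eta ,
\]
and $\|f^*s\|_{f^*\eta}=\|s\|_\eta$ for every automorphism $f$.

The flow of $J\xi$ preserves $\om_\phi$. It therefore changes $\phi$ by a constant, and this constant is zero because $\int e^{-\phi}$ is invariant. So $\mathcal L_{J\xi}$ is skew-Hermitian for $\|\cdot\|_\phi$. On holomorphic sections $\mathcal L_{J\xi}=i\mathcal L_\xi$. Hence $A=\mathcal L_\xi+kc/2$ is Hermitian for $\|\cdot\|_\phi$, and
\[
\|s\|_{\Sigma_t\phi}=\|e^{-tA}s\|_\phi .
\]
The same holds for $\phi'$ and $A'=\mathcal L_{\xi'}+kc'/2$.

By assumption, the norms $\|\cdot\|_{\Sigma_t\phi}$ and $\|\cdot\|_{\Sigma'_t\phi'}$ are equivalent, uniformly in $t\in\R$. If $As=\lambda s$, it follows that $\|e^{-tA'}s\|_{\phi'}\le Ce^{-\lambda t}$ for all $t\in\R$. Expanding $s$ in an orthogonal eigenbasis of $A'$ and letting $t\to\pm\infty$, we find $A's=\lambda s$. Thus $A=A'$.

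In particular $\mathcal L_{\xi-\xi'}$ acts as a scalar on $H^0(X,-kK_X)$. Since these sections embed $X$ in projective space, $\xi=\xi'$. Then $A=A'$ gives $c=c'$.
\end{proof}

\end{document}
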